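\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\title[Failure of the fractal Weyl law]{Failure of the fractal Weyl law\\ in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a scattering system whose classical flow is hyperbolic on a trapped set of dimension $2\mu+1$. The fractal Weyl law predicts that a sufficiently deep strip contains about $R^{1+\mu}$ resonances of modulus at most $R$. We disprove this in every dimension $n\geq3$. For each $\varepsilon>0$ we construct a smooth compactly supported perturbation of the Euclidean metric on $\R^n$ whose trapped set is hyperbolic and Ahlfors regular, with $1+\mu>n/2$, while every strip contains only $\cO(R^{1+\varepsilon})$ such resonances. The example follows from a general upper bound, proved with an anisotropic calculus attached to a coisotropic subspace. We also show that for an arbitrary hyperbolic trapped set the counting exponent is at most the smaller of the transverse dimensions of the stable and unstable laminations.
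\end{abstract}

\maketitle
\addtocounter{section}{1}

Let $g$ be a smooth Riemannian metric on $\R^n$ which is Euclidean outside a compact set. Suppose that its geodesic flow is hyperbolic on the set $K$ of trapped unit covectors, and write the upper box dimension of $K$ as $2\mu+1$. Sj\"ostrand--Zworski~\cite{SZ}, following Sj\"ostrand~\cite{Sj}, proved that the resonances of the Laplacian satisfy
\begin{equation}\label{e:SZ}
\#\{\lambda\in\Res(g)\colon|\lambda-R|\leq\gamma\}=\cO(R^{\mu+\varepsilon})\quad\text{as }R\to\infty
\end{equation}
for all $\gamma,\varepsilon>0$. The \emph{fractal Weyl law} is the conjecture that $\mu$ is the true exponent once $\gamma$ is large; see Lu--Sridhar--Zworski~\cite{LSZ} and the surveys~\cite{No,Zw17}. Even in its averaged form, which predicts about $R^{1+\mu}$ resonances in $[1,R]-i[0,\gamma]$, it has remained open.

The exponent $\mu$ comes from covering $K$ by round cells of radius $h^{1/2}$, where $h=1/R$. The uncertainty principle allows many other shapes, since a cell can be lengthened in one direction and shortened in the conjugate one. When $n=2$ nothing is gained in this way, because the stable and unstable slices of a basic set have the same dimension. When $n\geq3$ the flow may expand at several different rates, and this symmetry can be lost.

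We show that the conjecture then fails. We borrow the main idea from the work of Dyatlov--J\'ez\'equel~\cite{DJ} on a different question, the supports of semiclassical measures for quantum cat maps. When one direction expands faster than all the others, they use a calculus attached to a coisotropic subspace to treat the fast and slow variables at different scales, and so reduce to the fast variables alone. In our example the slow variables account for almost all of the transverse dimension of $K$, and a calculus of this kind removes them from the resonance count.

\subsection{Setting and the counterexample}

All metrics on $\R^n$ below are smooth and Euclidean outside a compact set. The resolvent $(-\Delta_g-\lambda^2)^{-1}\colon L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically from the upper half-plane across the positive real axis. We write $\Res(g)$ for its poles, repeated according to multiplicity; see~\cite[Chapter~4]{DZ}.

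Put $p=\frac12|\xi|_g^2$ and let $\varphi_t$ be its Hamiltonian flow. The \emph{trapped set} $K\subset\{p=\frac12\}$ is the union of the trajectories which are bounded in both time directions. Hyperbolicity always means uniform hyperbolicity. A compact set is \emph{Ahlfors regular} of dimension $d$ if it carries a measure giving mass comparable to $r^d$ to every ball of radius $r\leq1$ centered on the set. Its Hausdorff and box dimensions then both equal $d$.

\begin{theo}\label{t:counter}
Let $n\geq3$ and $\varepsilon>0$. There is a metric $g$ on $\R^n$ with the following properties.
\begin{enumerate}
\item The geodesic flow is hyperbolic on $K$, and $K$ consists of two suspended horseshoes exchanged by time reversal.
\item The set $K$ is Ahlfors regular of dimension $2\mu+1>n-1$.
\item For every $\gamma>0$ we have
\begin{equation}\label{e:counter}
\#\{\lambda\in\Res(g)\colon|\lambda-R|\leq\gamma\}=\cO(R^{\varepsilon})\quad\text{as }R\to\infty.
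\end{equation}
\end{enumerate}
\end{theo}

Summing~\eqref{e:counter} gives $\cO(R^{1+\varepsilon})$ resonances in $[1,R]-i[0,\gamma]$, however large $\gamma$ is. The conjectured number is $R^{1+\mu}\geq R^{n/2}$.

Our metrics are not generic. We make no claim about the law for generic metrics, or in the special settings of surfaces, convex obstacles, potentials on flat space, and constant curvature.

\subsection{Further results}

We deduce~\eqref{e:counter} from a general bound. Write points of $\R^n$ as $(b,y)\in\R^{n-m}\times\R^m$, and points of $T^*\R^n$ as $(w,y,\eta)$, where $w\in T^*\R^{n-m}$ and $\eta$ is dual to $y$.

\begin{defi}\label{d:fibers}
Let $g_\Sigma$ be a metric on an open set $\Sigma\subset\R^{n-m}$, with Hamiltonian $p_\Sigma$. Let $K_\Sigma\subset S^*\Sigma$ be a compact locally maximal hyperbolic set of its geodesic flow. We say that $g$ has \emph{hyperbolic fibers over} $K_\Sigma$ if $w(K)=K_\Sigma$ and, near $K$,
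\begin{equation}\label{e:fibers}
p(w,y,0)=p_\Sigma(w),\qquad \partial_{y_i}p=\ell_i\,\eta_i\quad(1\leq i\leq m)
\end{equation}
for some smooth nonvanishing functions $\ell_i(w,y,\eta)$.
\end{defi}

Since $\dot\eta_i=-\ell_i\eta_i$, the set $K$ then lies in the coisotropic subspace $\{\eta=0\}$. Its extent in $y$ is unrestricted.

\begin{theo}\label{t:fibers}
Assume that $g$ has hyperbolic fibers over $K_\Sigma$, and let $2\nu+1$ be the upper box dimension of $K_\Sigma$. Then~\eqref{e:SZ} holds with $\nu$ in place of $\mu$.
\end{theo}

Our last result assumes only hyperbolicity. Let $W^+_s(\zeta)$ and $W^-_s(\zeta)$ be the balls of radius $s$ about $\zeta\in K$ in its weak unstable and weak stable manifolds. Fix a small $s_0>0$. For a compact invariant set $K'\subset K$, let $\mathcal C_\pm(\delta)$ be the least number of points $\zeta_j\in K'$ such that every $W^\pm_{s_0}(\zeta)$, $\zeta\in K'$, lies in the $\delta$-neighborhood of some $W^\pm_{2s_0}(\zeta_j)$. The \emph{transverse dimensions} of $K'$ are
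$$
d_\pm(K'):=\limsup_{\delta\to0}\frac{\log\mathcal C_\pm(\delta)}{\log(1/\delta)}.
$$

\begin{theo}\label{t:min}
Assume that the flow is hyperbolic on $K$, and that $K$ is the disjoint union of compact invariant sets $K_1,\dots,K_J$. Then~\eqref{e:SZ} holds with $\mu$ replaced by
$$
\max_{1\leq k\leq J}\min\big(d_+(K_k),d_-(K_k)\big).
$$
\end{theo}

For a basic set with Lipschitz holonomies and Ahlfors regular slices, $d_+$ and $d_-$ are the dimensions of the stable and unstable slices, and $\mu=\frac12(d_++d_-)$. Theorem~\ref{t:min} replaces this mean by a minimum. For $n\geq4$ even the minimum can be too large; see the remark at the end of Appendix~\ref{s:example}.

\subsection{Overview of history}

Bounds of the form~\eqref{e:SZ} were proved for Schottky quotients by Guillop\'e--Lin--Zworski~\cite{GLZ}, for asymptotically hyperbolic manifolds by Datchev--Dyatlov~\cite{DD}, and for convex obstacles by Nonnenmacher--Sj\"ostrand--Zworski~\cite{NSZ}. Smaller exponents were obtained by Dyatlov~\cite{Dy} and Dyatlov--Galkowski~\cite{DG} in strips of limited depth, which is compatible with the conjecture. See Cunningham~\cite{Cu} for recent refinements on hyperbolic surfaces. Our bounds hold in strips of every depth.

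The known lower bounds, such as those of Jakobson--Naud~\cite{JN}, fall short of the predicted exponent. The conjecture is supported by numerical studies of three discs in the plane~\cite{LSZ} and of four balls in $\R^3$~\cite{EMW}. Nonnenmacher--Zworski~\cite{NZ07} verified its analogue for a Walsh-quantized baker's map, a discrete model in which special choices of parameters are also known to give fewer eigenvalues. We know of no earlier counterexample for a differential operator.

Besides~\cite{DJ}, several earlier ideas enter the proofs. The calculus of~\cite{DJ} extends the Lagrangian calculus of Dyatlov--Zahl~\cite{DZa}. Counting resonances by means of an approximate inverse built from long time propagation is the method of~\cite{Dy,DG}. The proof of Theorem~\ref{t:min} uses the alignment of propagated states with unstable manifolds, as in~\cite{AN,NZ09}. Faure--Tsujii~\cite{FT} optimized the shape of phase space cells to count Ruelle resonances, and Kelmer~\cite{Ke} used invariant coisotropic subtori to build exceptional eigenfunctions of cat maps. That a slow variable driven by a fast chaotic system has an invariant graph of large dimension goes back to Kaplan--Mallet-Paret--Yorke~\cite{KMY}.

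\subsection{Outline of the proof}

Take $n=3$. We first build a metric on the plane which traps a horseshoe running around a circle, together with its time reverse. The horseshoe has two symbols and expands very strongly in each turn, so its slices have small dimension $\nu$. We then add a variable $y$ and arrange that one turn acts, after rescaling $y$, by
$$
y\mapsto2y+\omega,\qquad\eta\mapsto\eta/2,
$$
where $\omega\in\{0,1\}$ is the current symbol. On a trapped trajectory $\eta=0$, and the binary digits of $-y$ are the future symbols. Hence $y$ fills an interval. Since $y$ is the slower unstable direction, the trapped set has dimension $2+\nu$.

At a fixed value of $w$, this interval meets $h^{-1/2}$ round cells. It is nevertheless contained in the single rectangle $\{|y|\leq C,\ |\eta|\leq h^\rho\}$, which holds only $\cO(h^{\rho-1})$ quantum states. Here $\rho<1$ can be close to~$1$. To turn this into a count, we show that symbols adapted to such rectangles, and to the scale $h^{\rho/2}$ in $w$, obey Egorov's theorem near $\{\eta=0\}$. Propagating for a logarithmic time then produces a left inverse of the complex scaled operator up to an error of rank about $h^{-\nu}$, and Jensen's formula finishes the proof.

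\subsection{Structure of the paper}

\begin{itemize}
\item \S\ref{s:prelim} sets up the anisotropic calculus and recalls the facts we use about complex scaling and hyperbolic sets.
\item \S\ref{s:proofs} derives Theorems~\ref{t:counter}--\ref{t:min} from two rank bounds and the construction of the metric.
\item \S\ref{s:rank} proves the rank bounds.
\item Appendix~\ref{s:example} constructs the metric.
\end{itemize}

\noindent\textbf{Notation:} constants are independent of $h$, and $\cO(\cdot)$ applied to an operator refers to its norm on $L^2(\R^n)$.

\section{Preliminaries}\label{s:prelim}

\subsection{Semiclassical quantization}

We use the Weyl quantization $\Op_h$; see~\cite{Zw12} for its standard properties. Multiplication by $(\det g)^{1/4}$ identifies the Riemannian $L^2$ space with $L^2(\R^n)$. After this identification
$$
P:=-\tfrac12h^2\Delta_g=\Op_h(p)+h^2V,\qquad V\in C_c^\infty(\R^n).
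$$
We put $U(t):=e^{-itP/h}$.

\subsubsection{An anisotropic calculus}

Fix $\rho\in(\frac12,1)$. The following class is a variant of the one in~\cite[\S2.1.4]{DJ}, with separate scales for $w$ and $y$.

\begin{defi}
Let $h^\rho\leq\delta\leq r\leq1$ and $r\geq h^{\rho/2}$. A symbol $c$ lies in $S_{\delta,r}$ if
$$
|\partial_w^\alpha\partial_y^\beta\partial_\eta^{\beta'}c|\leq C_{\alpha\beta\beta'}\,r^{-|\alpha|}\delta^{-|\beta'|}.
$$
\end{defi}

Equivalently, $c$ has bounded derivatives in the \emph{rescaled variables} $(w/r,y,\eta/\delta)$. The largest of these classes has $\delta=h^\rho$ and $r=h^{\rho/2}$. A unitary dilation in $b$ conjugates
\begin{equation}\label{e:rescale}
\Op_h(c)\quad\text{to}\quad\Op_{\tilde h}\big(c(h^{\rho/2}w,y,h^\rho\eta)\big),\qquad\tilde h:=h^{1-\rho}.
\end{equation}
Consequently these operators are bounded on $L^2$ and their products have the usual expansion, uniformly in $\delta,r$. In particular, modulo $\cO(h^\infty)$, the symbol of a product is supported in the intersection of the supports.

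\subsubsection{Propagation}

\begin{lemm}\label{l:egorov}
Assume that $\partial_yp=0$ on $\cV\cap\{\eta=0\}$, where $\cV$ is open. Fix $T\in\R$ and a compact set $Z$ with $\varphi_t(Z)\subset\cV$ for all $t$ between $0$ and $T$. If $c\in S_{\delta,r}$ is supported in $Z\cap\{|\eta|\leq C\delta\}$, then
$$
U(T)\Op_h(c)U(-T)=\Op_h(c')+\cO(h^\infty)
$$
for some $c'\in S_{\delta,r}$ supported in $\varphi_T(\supp c)$. The estimates are uniform in $\delta,r$, in bounded $T$, and for $c$ in bounded subsets of $S_{\delta,r}$.
\end{lemm}

\begin{proof}
1. By Hamilton's equations, $\eta\circ\varphi_t$ and $\partial_y(w\circ\varphi_t)$ vanish on $\{\eta=0\}$ near $Z$. Since $\delta\leq r$, all derivatives of positive order of $\varphi_t$ are therefore bounded in the rescaled variables on $\{|\eta|\leq C\delta\}$. The same is true of its inverse. So $c_t:=c\circ\varphi_{-t}$ is bounded in $S_{\delta,r}$ and supported in $\{|\eta|\leq C'\delta\}$.

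2. The expansion of $\frac ih[\Op_h(p),\Op_h(c_t)]$ consists of $\{p,c_t\}$ and multiples of terms
$$
h^{j-1}\big(\partial_w^{j_1}\partial_y^{j_2}\partial_\eta^{j_3}p\big)\big(\partial_w^{j_1}\partial_\eta^{j_2}\partial_y^{j_3}c_t\big),\qquad j=j_1+j_2+j_3\geq3.
$$
Such a term has size $h^{-1}(h/r)^{j_1}(h/\delta)^{j_2}h^{j_3}$ in $S_{\delta,r}$. When $j_3=0<j_2$ there is an extra factor $\delta$, because the derivative of $p$ vanishes at $\eta=0$. Thus the size is at most $(h/\delta)^{j-1}$ if $j_1<j$, and at most $h^{j/2-1}$ if $j_1=j$. Both are at most $h^{(1-\rho)(j-2)}$. The terms coming from $h^2V$ have size $h(h/\delta)^j$, $j\geq1$. Hence
$$
\partial_t\Op_h(c_t)+\tfrac ih[P,\Op_h(c_t)]=h^{1-\rho}\Op_h(e_t)+\cO(h^\infty)
$$
with $e_t\in S_{\delta,r}$ supported in $\supp c_t$. Duhamel's formula reduces the claim for $c$ to the same claim for the symbols $h^{1-\rho}e_t$. We iterate and sum asymptotically.
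\end{proof}

We will also apply the lemma with $r=1$ to a single pair $(y_i,\eta_i)$, regarding the other pairs as part of $w$.

\subsection{Complex scaling}\label{s:scaling}

Let $\widetilde P\colon H^2\to L^2$ be obtained from $P$ by complex scaling, through a small fixed angle, outside a large ball $\mathbb B$. Thus $\widetilde P=P$ on $\mathbb B$. For fixed $\Gamma>0$ put
$$
\Omega_\Gamma:=\{z\in\mathbb C\colon|z-\tfrac12|<\Gamma h\}.
$$
For small $h$ the eigenvalues of $\widetilde P$ in $\Omega_\Gamma$, with algebraic multiplicity, are exactly the numbers $\frac12h^2\lambda^2\in\Omega_\Gamma$ with $\lambda\in\Res(g)$; see~\cite[\S4.5]{DZ}.

Let $q\in C_c^\infty(T^*\mathbb B)$ be nonnegative and positive on $K$, and put $Q:=\Op_h(q)$. We use two standard consequences of propagation of singularities; see~\cite{DG} and~\cite[Chapter~6]{DZ}.
\begin{itemize}
\item For small $h$, the inverse $R_Q(z):=(\widetilde P-iQ-z)^{-1}$ exists on $\Omega_\Gamma$, is holomorphic, and is $\cO(h^{-1})$.
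\item Let $\mathcal F$ be the closure of $\bigcup_{t\geq0}\varphi_t(\supp q)$. If $c\in C_c^\infty(T^*\mathbb B)$ and $\supp c\cap\mathcal F=\emptyset$, then
\begin{equation}\label{e:outgoing}
\Op_h(c)R_Q(z)Q=\cO(h^\infty).
\end{equation}
\end{itemize}

\subsection{Hyperbolic sets}\label{s:hyp}

Let $K'$ be a compact locally maximal hyperbolic set of a geodesic flow. We use the following facts; see~\cite{FH}.
\begin{itemize}
\item The local weak stable and unstable manifolds are Lagrangian and form a bounded family in $C^\infty$.
\item Fix $T_1\geq1$. If $\bar\zeta_j\in K'$ and $d(\varphi_{T_1}\bar\zeta_j,\bar\zeta_{j+1})\leq s$ with $s$ small, then there are $\zeta_j\in K'$ with $d(\zeta_j,\bar\zeta_j)\leq Cs$ and $\zeta_{j+1}=\varphi_{t_j}\zeta_j$, where $|t_j-T_1|\leq Cs$.
\item Consider a pseudo-orbit made of segments of duration between $1$ and a fixed constant, with jumps of size at most $s$. If it stays in a sufficiently small fixed neighborhood of $K'$ during $[-t,t]$, then at time $0$ it is within $C(s+e^{-t/C})$ of $K'$.
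\end{itemize}

\section{Proofs of Theorems~\ref{t:counter}--\ref{t:min}}\label{s:proofs}

\subsection{Reduction to a cut-off propagator}

\begin{lemm}\label{l:cutoffs}
Let $\cV$ be a bounded open neighborhood of $K$. There is $a\in C_c^\infty(\cV;[0,1])$, equal to $1$ near $K$, such that the following hold when $T$ is large and $\supp q$ is close enough to $K$:
\begin{enumerate}
\item for $|t|\leq1$, we have $\varphi_t(\supp a)\subset\cV$ and $a=1$ near $\varphi_t(\supp q)$;
\item every trajectory segment with both endpoints in $\supp a$ lies in $\cV$;
\item $a=1$ near $\mathcal F\cap\varphi_{-T}(\supp a)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Consider points $\zeta_j$ and times $s_j,t_j\geq0$ such that $\varphi_{-s_j}\zeta_j$ tends to $K$. Suppose that $\varphi_{t_j}\zeta_j$ either tends to $K$, or stays bounded while $t_j\to\infty$. Large balls are geodesically convex, so these segments stay in a compact set. Pass to a subsequence along which $\zeta_j\to\zeta$ and both times converge in $[0,\infty]$. If one of the times has a finite limit, then $\zeta\in K$ by invariance. Otherwise $\zeta$ is trapped in both directions, so again $\zeta\in K$.

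The first alternative gives~(2) once $\supp a$ is close to $K$. With $a$ fixed, the second gives~(3). Property~(1) follows from the invariance of $K$.
\end{proof}

Having chosen $\cV,a,T,q$, we take $\mathbb B$ so large that $T^*\mathbb B$ contains $\varphi_t(\overline{\cV})$ for $|t|\leq T$. Put
$$
A:=\Op_h(a),\qquad M:=AU(T)A,\qquad E(z):=e^{iTz/h}.
$$
Then $\|M\|\leq1+\cO(h)$.

Let $F,F'$ be holomorphic families of bounded operators on $L^2$, defined for $z\in\Omega_\Gamma$. We write $F\equiv F'$ if for every $L$ there is another such family $Y$ with
$$
F(z)-F'(z)=Y(z)(\widetilde P-z)+\cO(h^L)\quad\text{on }H^2.
$$
This relation is preserved under left multiplication by holomorphic families of norm $\cO(h^{-C})$.

If $c\in S_{\delta,r}$ is supported in $\supp a$ and $|t|\leq T$, then
$$
\Op_h(c)\big(I-e^{itz/h}U(t)\big)=\frac ih\int_0^te^{isz/h}\Op_h(c)U(s)(P-z)\,ds.
$$
By the choice of $\mathbb B$, replacing $P$ with $\widetilde P$ on the right costs $\cO(h^\infty)$. Therefore
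\begin{equation}\label{e:shift}
\Op_h(c)\equiv e^{itz/h}\Op_h(c)U(t).
\end{equation}

\begin{lemm}\label{l:iterate}
We have $I\equiv-iR_QQ$. Moreover $A\equiv E^NM^NA$ whenever $N=\cO(\log(1/h))$.
\end{lemm}

\begin{proof}
The first claim is the identity $I=R_Q(\widetilde P-z)-iR_QQ$. By Lemma~\ref{l:cutoffs}(3), there is $c\in C_c^\infty(T^*\mathbb B)$ supported away from $\mathcal F$ and equal to $1$ near $\varphi_{-T}(\supp a)\cap\supp(1-a)$. The first claim and~\eqref{e:outgoing} give $\Op_h(c)\equiv0$. By the usual Egorov theorem,
$$
AU(T)(I-A^2)=AU(T)(I-A^2)\Op_h(c)+\cO(h^\infty)\equiv0.
$$
Now~\eqref{e:shift} gives $A\equiv EAU(T)\equiv EMA$. This can be iterated, since $E^jM^j$ is polynomially bounded in $1/h$ for $j\leq N$.
\end{proof}

\subsection{Main estimates}

\begin{defi}
We say that $Q$ \emph{compresses to rank} $D=D(h)$ if there are an integer $N\asymp\log(1/h)$ and a constant $C_1$ such that, for every $\Gamma$,
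$$
Q\equiv E^N\mathcal B\quad\text{on }\Omega_\Gamma,
$$
where $\mathcal B(z)$ is holomorphic, has rank at most $D$, and is $\cO_\Gamma(h^{-C_1})$.
\end{defi}

\begin{lemm}\label{l:count}
If $Q$ compresses to rank $D$, then for every $\gamma$ the number of resonances with $|\lambda-h^{-1}|\leq\gamma$ is $\cO(D\log(1/h))$.
\end{lemm}

\begin{proof}
Put $\mathcal A:=-iE^NR_Q\mathcal B$. By Lemma~\ref{l:iterate}, $I\equiv\mathcal A$. So for small $h$
$$
Y(z)(\widetilde P-z)=I-\mathcal E(z)-\mathcal A(z),\qquad\|\mathcal E(z)\|\leq\tfrac12,
$$
with all terms holomorphic. Consider $k(z):=\det(I-(I-\mathcal E)^{-1}\mathcal A)$.

A Jordan chain $u_0,\dots,u_{l-1}$ of $\widetilde P$ at $z_1$ gives a polynomial $u(z)=\sum_j(z-z_1)^ju_j$ such that $(\widetilde P-z)u(z)$ vanishes to order $l$ at $z_1$. The same is then true of $(I-\mathcal E-\mathcal A)u(z)$. Applying this to a Jordan basis, we see that the order of vanishing of $k$ at $z_1$ is at least the multiplicity of that eigenvalue; see~\cite[Appendix~C]{DZ}.

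Since $\mathcal A$ has rank at most $D$ and polynomially bounded norm,
$$
\log|k(z)|\leq C_\Gamma D\log(1/h)\quad\text{on }\Omega_\Gamma.
$$
At $z_0=\frac12+i\gamma_0h$ we have $|E^N|=e^{-\gamma_0NT}$. Both $N$ and $C_1$ are independent of $\Gamma$, so we can fix $\gamma_0$, independently of $\Gamma$, such that $\|\mathcal A(z_0)\|\leq\frac14$ for small $h$. Then $|k(z_0)|\geq2^{-D}$. The resonances in question correspond to points of $\Omega_{2\gamma}$. Take $\Gamma=10(\gamma+\gamma_0)$ and apply Jensen's formula on the disc of radius $\Gamma h/2$ about $z_0$.
\end{proof}

The next two statements are proved in~\S\ref{s:rank}. In each of them $\cV,a,T,q$ are chosen suitably, subject to Lemma~\ref{l:cutoffs}.

\begin{prop}\label{p:fibers}
In the setting of Theorem~\ref{t:fibers}, for each $\varepsilon>0$ the operator $Q$ compresses to rank $\cO(h^{-\nu-\varepsilon})$.
\end{prop}

\begin{prop}\label{p:min}
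Let $d$ be the exponent in Theorem~\ref{t:min}. In the setting of that theorem, for each $\varepsilon>0$ the operator $Q$ compresses to rank $\cO(h^{-d-\varepsilon})$.
\end{prop}

\subsection{End of the proofs}

Theorems~\ref{t:fibers} and~\ref{t:min} follow from these propositions and Lemma~\ref{l:count}, with $h=1/R$.

For Theorem~\ref{t:counter}, take the metric of Proposition~\ref{p:example} below, with $0<\nu<\varepsilon$. That proposition gives properties~(1) and~(2), with $2\mu+1=n-1+\nu$. It also shows that Theorem~\ref{t:fibers} applies with exponent $\nu$, which gives~(3).\qed

\section{Rank bounds}\label{s:rank}

Suppose that $K$ is a disjoint union of finitely many compact invariant sets $K_k$. We then take $\cV$ to be a disjoint union of neighborhoods of these sets, and write $A=\sum A_k$ accordingly. Put $M_k:=A_kU(T)A_k$. By Lemma~\ref{l:cutoffs}(2), $A_kU(T)A_{k'}=\cO(h^\infty)$ for $k\neq k'$. Together with Lemma~\ref{l:iterate} this gives
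\begin{equation}\label{e:pieces}
M^NA=\sum_kM_k^NA_k+\cO(h^\infty),\qquad A_k\equiv E^NM_k^NA_k.
\end{equation}

\subsection{Proof of Proposition~\ref{p:fibers}}

Split $K$ according to the signs of $\ell_1,\dots,\ell_m$. By~\eqref{e:pieces} we may work with one piece at a time, so we assume that the signs are constant. Take $\cV$ small enough that~\eqref{e:fibers} holds on it, that $|\eta|<1$ and $|\ell_i|\geq\ell_0>0$ there, and that the last fact of~\S\ref{s:hyp} applies to $K_\Sigma$ near $w(\cV)$. Take $T$ with $e^{-\ell_0T}\leq\frac15$. Put
$$
\delta:=h^\rho,\qquad r:=h^{\rho/2},\qquad N:=\lceil C_2\log(1/h)\rceil,
$$
where $\rho$ is close to $1$ and $C_2$ is large.

Let $Z:=\supp a\cap\varphi_{-T}(\supp a)$. Trajectories starting near $Z$ stay in $\cV$ up to time $T$, and $M$ is microlocalized to $Z$ on the right. So Lemma~\ref{l:egorov} gives
\begin{equation}\label{e:step}
\varphi_T(Z\cap\supp c)\cap\supp c'=\emptyset\quad\Longrightarrow\quad\Op_h(c')M\Op_h(c)=\cO(h^\infty)
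\end{equation}
whenever $c,c'$ lie in a class $S_{\delta',r'}$ and $c$ is supported in $\{|\eta|\leq C\delta'\}$. There is an analogous statement for $M^*$ and $\varphi_{-T}$.

\subsubsection{Localization to the coisotropic subspace}

Fix $\chi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. Put
$$
\delta_j:=\max(2^{-j},\delta),\qquad X_{i,j}:=\chi(hD_{y_i}/\delta_j),\qquad X:=\prod_{i=1}^m\chi(hD_{y_i}/\delta).
$$
If $\ell_i>0$, then $|\eta_i\circ\varphi_T|\leq\frac15|\eta_i|$ on $Z$. Applying~\eqref{e:step} to the single pair $(y_i,\eta_i)$, we get
$$
M(I-X_{i,0})=\cO(h^\infty),\qquad(I-X_{i,j+1})MX_{i,j}=\cO(h^\infty),
$$
uniformly in $j$. Hence a product of at least $N$ factors $M$ changes by $\cO(h^\infty)$ when multiplied on the left by $X_{i,N}=\chi(hD_{y_i}/\delta)$. If $\ell_i<0$, the same argument for $M^*$ gives this conclusion for multiplication on the right.

The argument is unaffected if the factors $M$ are separated by uniformly bounded operators commuting with $D_y$. Thus, in any such product of length $\cO(N)$, \emph{we may insert or delete $X$ at each position which has at least $N$ factors $M$ on both sides}. The error is $\cO(h^\infty)$. In particular,
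\begin{equation}\label{e:X}
M^{4N}=M^N(MX)^{2N}M^N+\cO(h^\infty).
\end{equation}

\subsubsection{Localization in the base}

Write $w\to w'$ if there is $\zeta\in Z$ such that
$$
\max_i|\eta_i(\zeta)|\leq2\delta,\qquad|w-w(\zeta)|\leq2r,\qquad|w'-w(\varphi_T\zeta)|\leq2r.
$$
For $j\geq1$, let $W_j^+$ be the set of last points, and $W_j^-$ the set of first points, of chains with $j$ arrows. By mollification choose $c_j^\pm(w)$, bounded in $S_{\delta,r}$, equal to $1$ on the $r/2$-neighborhood of $W_j^\pm$ and supported in its $r$-neighborhood. Put $C_j^\pm:=\Op_h(c_j^\pm)$ and $C_0^\pm:=I$. These operators commute with $D_y$. By~\eqref{e:step},
$$
(I-C_{j+1}^+)MXC_j^+=\cO(h^\infty),\qquad C_j^-MX(I-C_{j+1}^-)=\cO(h^\infty).
$$
So we may insert $C_N^-C_N^+$ in the middle of~\eqref{e:X}. Deleting all the factors $X$ except the central one, we obtain
$$
M^{4N}=M^{2N}XC_N^-C_N^+M^{2N}+\cO(h^\infty).
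$$
Two applications of Lemma~\ref{l:iterate} now give
\begin{equation}\label{e:middle}
A\equiv E^{4N}M^{4N}A\equiv E^{2N}M^{2N}XC_N^-C_N^+A\equiv E^{2N}M^{2N}\Op_h(c),
\end{equation}
where $c\in S_{\delta,r}$ is supported in $\supp a\cap\supp c_N^+\cap\supp c_N^-\cap\{|\eta|\leq C\delta\}$.

By~\eqref{e:fibers}, along a segment of duration $T$ in $\cV$ with $\eta=\cO(\delta)$, the variable $w$ follows the geodesic flow $\varphi_t^\Sigma$ of $g_\Sigma$ up to $\cO(\delta)$. After normalizing covectors to unit length, a chain of arrows is therefore a pseudo-orbit of $\varphi_t^\Sigma$ near $K_\Sigma$ with jumps $\cO(r)$. Let $\hat w$ denote the normalization of $w$. For large $C_2$, the last fact of~\S\ref{s:hyp} gives
\begin{equation}\label{e:near}
d(\hat w,K_\Sigma)\leq Cr\quad\text{on }\supp c.
\end{equation}

\subsubsection{The energy and flow directions}

1. On $\cV\cap\{|\eta|\leq C\delta\}$, the derivatives of positive order of $(p-\frac12)/r$ are bounded in the rescaled variables. So we may split $c=c_0+c_1$ within $S_{\delta,r}$, where $c_0:=c\,\chi((p-\frac12)/r)$.

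The symbol $e:=c_1/(p-\frac12)$ lies in $r^{-1}S_{\delta,r}$. The product formula gives
$$
\Op_h(e)(P-\tfrac12)=\Op_h(c_1)+h^{1-\rho}\Op_h(c_2)+\cO(h^\infty)
$$
with $c_2\in S_{\delta,r}$ supported in $\supp c_1$. The left side is $\equiv(z-\frac12)\Op_h(e)$, and $(z-\frac12)e\in h^{1-\rho}S_{\delta,r}$. Thus, modulo $\equiv$, we can replace $c_1$ by a symbol smaller by a factor $h^{1-\rho}$, with no larger support and with polynomial dependence on $z$. Iteration gives $\Op_h(c_1)\equiv0$.

2. On $\supp c_0$ we have $|p_\Sigma-\frac12|\leq Cr$, and so $d(w,K_\Sigma)\leq Cr$ by~\eqref{e:near}. Locally $K_\Sigma$ is the product of a flow interval and a set of upper box dimension at most $2\nu$. Hence there are $\cO(r^{-2\nu-\varepsilon})$ points $w_k\in K_\Sigma$ such that the arcs $\{\varphi_t^\Sigma(w_k)\colon|t|\leq1\}$ are $r$-dense in $K_\Sigma$.

Use a partition of unity in $w$ at scale $r$ to split $c_0$ into $\cO(h^{-n})$ symbols. Each piece $c'$ is supported where $|w-\varphi_t^\Sigma(w_k)|\leq Cr$, for some $k$ and some $|t|\leq1$. By~\eqref{e:shift} and Lemma~\ref{l:egorov},
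\begin{equation}\label{e:section}
\Op_h(c')\equiv e^{itz/h}\Op_h(c')U(t)\Op_h(d_k),\qquad d_k:=d\Big(\frac{w-w_k}r,y,\frac\eta\delta\Big),
\end{equation}
where $d\in C_c^\infty(\R^{2n})$ is a fixed function equal to $1$ on a large ball.

3. By a phase space translation and~\eqref{e:rescale}, $\Op_h(d_k)$ is unitarily equivalent to $\Op_{\tilde h}(d)$. Composing with a spectral projector of the harmonic oscillator shows that the latter is within $\cO(h^\infty)$ of an operator of rank $\cO(\tilde h^{-n})$.

Since $Q=QA+\cO(h^\infty)$, equations~\eqref{e:middle} and~\eqref{e:section} give $Q\equiv E^{2N}\mathcal B$. Here $\mathcal B$ is holomorphic, has norm $\cO_\Gamma(h^{-n})$, and has rank
$$
\cO\big(r^{-2\nu-\varepsilon}h^{-n(1-\rho)}\big).
$$
This is $\cO(h^{-\nu-\varepsilon})$ when $\rho$ is close enough to $1$.\qed

\subsection{Proof of Proposition~\ref{p:min}}

Fix $\phi\in C_c^\infty((-1,1))$ with integral $1$, and put
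$$
\Phi(z):=\int\phi(t)e^{itz/h}U(t)\,dt.
$$
Integration by parts gives $(P-\frac12)^l\Phi=\cO(h^l)$ for every $l$. By~\eqref{e:shift} and Lemmas~\ref{l:cutoffs}(1) and~\ref{l:iterate},
$$
Q\equiv Q\Phi\equiv Q\Phi A\equiv E^NQ\Phi M^NA\Phi.
$$
Take $N:=\lceil\log_2(1/h)\rceil$ and $0<\varepsilon<\frac14$. For each $k$ we will find an orthogonal projector $\Pi$, independent of $z$, such that
\begin{equation}\label{e:range}
(I-\Pi)M_k^NA_k\Phi=\cO(h^\infty),\qquad\operatorname{rank}\Pi=\cO(h^{-d_+(K_k)-(3n+1)\varepsilon}).
\end{equation}
Applied to the adjoint, with time reversed, the same proof gives $\Phi M_k^NA_k(I-\Pi')=\cO(h^\infty)$, where $\Pi'$ obeys the rank bound with $d_-$. Choosing the better of the two for each term of~\eqref{e:pieces} proves the proposition. It remains to show~\eqref{e:range}.

\subsubsection{Decomposition into words}

For $\zeta\in K$ put $f_1^\zeta:=p-\frac12$. Choose real functions $f_2^\zeta,\dots,f_n^\zeta$, bounded in $C_c^\infty$, such that $f_1^\zeta,\dots,f_n^\zeta$ define the local weak unstable manifold of $\zeta$ in a ball of fixed radius, with uniformly independent differentials.

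Let $\zeta'=\varphi_t\zeta$ with $t$ close to a fixed time $T_1$. By invariance of the unstable manifolds, near $\zeta$ we have
\begin{equation}\label{e:defining}
f_l^{\zeta'}\circ\varphi_{T_1}=\sum_{l'=1}^nb_{ll'}f_{l'}^\zeta,\qquad2\leq l\leq n,
\end{equation}
with uniformly smooth coefficients. At $\zeta$, the matrix $(b_{ll'})_{l,l'\geq2}$ represents $d\varphi_{T_1}$ on the normal space to the unstable manifold inside $\{p=\frac12\}$. It is therefore exponentially small in $T_1$. Fix $T_1$ large. Then, for $|t-T_1|\leq s_1$ and on the ball $B(\zeta,s_1)$, with $s_1>0$ small, we have
\begin{equation}\label{e:contract}
\sum_{l'\geq2}\sup|b_{ll'}|\leq\tfrac14.
\end{equation}

Let $s\ll s_1$, take $\cV$ inside the $s/2$-neighborhood of $K$, and take $T\in T_1\mathbb N$. Insert a fixed finite microlocal partition of unity at the multiples of $T_1$, using Lemma~\ref{l:cutoffs}(2). Up to $\cO(h^\infty)$, this writes $M_k^NA_k$ as a sum of $\cO(h^{-C})$ words
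$$
B_{N'}U(T_1)B_{N'-1}\cdots U(T_1)B_0,\qquad N':=NT/T_1.
$$
The $B_j$ belong to a fixed finite set of pseudodifferential operators, and $B_j$ is microlocalized in a ball $B(\bar\zeta_j,s)$ with $\bar\zeta_j\in K_k$.

A word is $\cO(h^\infty)$ unless $d(\varphi_{T_1}\bar\zeta_j,\bar\zeta_{j+1})\leq Cs$ for all $j$. Fix a word satisfying this condition, and let $\zeta_j\in K_k$ be the shadowing points from~\S\ref{s:hyp}. For small $s$, both~\eqref{e:defining} and~\eqref{e:contract} hold for $(\zeta,\zeta')=(\zeta_j,\zeta_{j+1})$ near the wavefront set of $B_j$.

\subsubsection{Concentration on a leaf}

Put $\delta_j:=\max(2^{-j},h^{1-2\varepsilon})$ and
$$
F_{j,1}:=h^{\varepsilon-1}(P-\tfrac12),\qquad F_{j,l}:=\delta_j^{-1}\Op_h(f_l^{\zeta_j})\quad(l\geq2).
$$
Fix $L\in\mathbb N$. Let $\|u\|_j$ be the largest of the norms $\|F_{j,l_1}\cdots F_{j,l_i}u\|$ with $0\leq i\leq L$. We claim that
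\begin{equation}\label{e:onestep}
\|U(T_1)B_ju\|_{j+1}\leq C_0\|u\|_j\quad\text{for }h\leq h_0(L),
\end{equation}
where $C_0$ does not depend on $L$.

The operator $F_{j+1,1}=F_{j,1}$ commutes with $U(T_1)$. For $l\geq2$, Egorov's theorem and~\eqref{e:defining} give
$$
U(-T_1)F_{j+1,l}U(T_1)=\frac{h^{1-\varepsilon}}{\delta_{j+1}}\Op_h(b_{l1})F_{j,1}+\frac{\delta_j}{\delta_{j+1}}\sum_{l'\geq2}\Op_h(b_{ll'})F_{j,l'}+h^\varepsilon B'
$$
microlocally near the wavefront set of $B_j$. Here the $b_{ll'}$ are cut off to $B(\zeta_j,s_1)$, and $B'$ is a uniformly bounded pseudodifferential operator. By~\eqref{e:contract}, the norms of the coefficients add up to at most $\frac12+o(1)$.

Substitute this into a product of at most $L$ factors, and move every $F_{j,l'}$ to the right of the coefficients and of $B_j$. The commutator of $F_{j,l'}$ with a compactly microlocalized pseudodifferential operator is $h^\varepsilon$ times another such operator. So the terms containing a commutator contribute $\cO_L(h^\varepsilon)\|u\|_j$, and the others contribute at most $\|B_j\|\,\|u\|_j$. This proves~\eqref{e:onestep}.

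Moving the factors $F_{0,1}$ to the right in the same way gives $\|\Phi u\|_0\leq C_L\|u\|$. Let $v$ be the result of applying our word to $\Phi u$, where $\|u\|=1$. Iterating~\eqref{e:onestep}, we get
\begin{equation}\label{e:regular}
\|v\|_{N'}\leq C_Lh^{-C},\qquad\delta_{N'}=h^{1-2\varepsilon},
\end{equation}
with $C$ independent of $L$ and of the word.

\subsubsection{Counting the leaves}

Choose a family of $\mathcal C_+(h)=\cO(h^{-d_+(K_k)-\varepsilon})$ leaves as in the definition of $d_+$. Cover each of them by a bounded number of charts of fixed size in which, after a unitary linear change of symplectic coordinates, the leaf is a graph $\{\xi=d\psi(x)\}$ with $\psi$ bounded in $C^\infty$.

For small $s$, the function $v$ is microlocalized in one such chart, belonging to a leaf which is $h$-close to the leaf of $\zeta_{N'}$. On the leaf of $\zeta_{N'}$, the functions $\xi_l-\partial_l\psi$ are $\cO(h)$ and have bounded derivatives. By interpolation they are $\cO(h^{1-\varepsilon})$ there in every $C^i$ norm. Taylor's formula then gives, near $\zeta_{N'}$,
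$$
\xi_l-\partial_l\psi=\sum_{l'}b'_{ll'}f_{l'}^{\zeta_{N'}}+\cO(h^{1-\varepsilon})_{C^\infty}.
$$

Let $\tilde v$ be obtained from $v$ by applying the metaplectic operator of the coordinate change and multiplying by $e^{-i\psi/h}$. Up to $\cO(h^\infty)$, it is supported inside a cube of fixed size. By~\eqref{e:regular} and the same commutator argument,
$$
\|\partial^\alpha\tilde v\|\leq C_\alpha h^{-C-2\varepsilon|\alpha|}\quad\text{for all }\alpha.
$$
Truncating its Fourier series at frequency $h^{-3\varepsilon}$ thus produces an error $\cO(h^\infty)$. So $v$ lies within $\cO(h^\infty)$ of a space of dimension $\cO(h^{-3n\varepsilon})$ which depends only on the chart. Let $\Pi$ project onto the sum of these spaces. There are polynomially many words, so~\eqref{e:range} follows.\qed

\appendix
\section{Construction of the metric}\label{s:example}

This appendix involves only classical dynamics. Its purpose is to prove

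\begin{prop}\label{p:example}
Let $n\geq3$. There are arbitrarily small $\nu>0$ and metrics $g$ on $\R^n$ such that:
\begin{enumerate}
\item $K$ is hyperbolic and consists of two suspended horseshoes exchanged by time reversal;
\item $K$ is Ahlfors regular of dimension $n-1+\nu$;
\item $g$ has hyperbolic fibers over a set $K_\Sigma$ of box dimension $1+2\nu$.
\end{enumerate}
\end{prop}

Put $m:=n-2$ and use polar coordinates $b=(1+x)(\cos\theta,\sin\theta)$ on $\R^2$. Let $\xi,\tau$ be dual to $x,\theta$. We consider metrics
\begin{equation}\label{e:ansatz}
g=dx^2+f^2\,d\theta^2+|dy-v\,d\theta|^2,
\end{equation}
where $f>0$, $v$ takes values in $\R^m$, and both $f-(1+x)$ and $v$ are compactly supported in $\{|x|\leq\frac12\}$. Such a metric is smooth on $\R^n$ and Euclidean outside a compact set. Its Hamiltonian is given by
\begin{equation}\label{e:ham}
2p=\xi^2+f^{-2}\sigma^2+|\eta|^2,\qquad\sigma:=\tau+v\cdot\eta.
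\end{equation}

\subsection{Trapping a single circle}

Fix the following data:
\begin{itemize}
\item a smooth $f_0(x)$, equal to $1+x^3/3$ for $|x|\leq\frac14$ and to $1+x$ for $|x|\geq\frac12$, with $f_0'>0$ away from $0$;
\item $\chi\in C_c^\infty((-\frac12,\frac12))$, equal to $1$ on $[-\frac14,\frac14]$;
\item $\psi\in C_c^\infty(\R^m;[0,1])$, equal to $1$ exactly on the closed unit ball;
\item $\mathsf L=\diag(l_1,\dots,l_m)$, with each $l_i=\pm\frac{\log2}{2\pi}$.
\end{itemize}
For $s>0$, let $g_1$ be the metric~\eqref{e:ansatz} with
$$
f=f_1:=1+x+\psi(y/s)\big(f_0(x)-1-x\big),\qquad v=v_1:=\chi(x)\psi(y/s)\,\mathsf Ly.
$$

\begin{lemm}\label{l:circle}
For small $s$, the only trapped geodesics of $g_1$ are the two orientations of the circle $\{x=0,\ y=0\}$.
\end{lemm}

\begin{proof}
The momentum $\tau$ is conserved, and $|\sigma-\tau|\leq Cs$ on $\{p=\frac12\}$. We have
$$
\dot x=\xi,\qquad\dot\xi=f_1^{-3}\sigma^2\,\partial_xf_1-f_1^{-2}\sigma\,\partial_xv_1\cdot\eta.
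$$
The function $\partial_xf_1$ is nonnegative and vanishes exactly on $\{x=0,\ |y|\leq s\}$. It is bounded below, uniformly in $s$, on the support of $\partial_xv_1$, and $\partial_xv_1=\cO(s)$.

1. Suppose that $|\tau|\geq C_3s$, with $C_3$ a large constant. The geodesic then avoids the axis $b=0$, and $\ddot x\geq\frac12f_1^{-3}\sigma^2\partial_xf_1$. If it is trapped, $x$ is bounded and convex, hence constant. Therefore $x=0$ and $|y|\leq s$ at all times. On this set $\dot\eta=-\sigma\mathsf L\eta$ and $\dot y=\eta+\sigma\mathsf Ly$. Since $\sigma$ is bounded away from $0$, boundedness forces $\eta=0$ and then $y=0$.

2. Suppose that $|\tau|\leq C_3s$. Then $\sigma=\cO(s)$, while $\partial_yv_1=\cO(1)$ and $\partial_yf_1=\cO(s^{-1})$. By~\eqref{e:ham}, along the geodesic the Hamiltonian vector field differs from the Euclidean one by $\cO(s)$. For small $s$ the geodesic therefore leaves the ball $B(0,2)$, which contains the perturbation, and it does not return.
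\end{proof}

\subsection{A thin horseshoe in the plane}

Fix $G\in C^\infty(\R;[-\frac14,1])$ and $X_*>0$ such that $G(X)=1$ for $|X|\geq X_*$ and the zeros of $G$ are $1,\dots,2^m$, all simple. Let $\kappa(\theta)\geq0$ be smooth and $2\pi$-periodic, with integral $1$ over a period. For $\Lambda,\varrho>0$ put
$$
F(x,\theta):=\Lambda\varrho^2\kappa(\theta)\int_0^{x/\varrho}G,\qquad f_\Sigma:=1+\frac{x^3}3+F.
$$
Equip the annulus $\Sigma=\{|x|<\frac14\}$ with $g_\Sigma=dx^2+f_\Sigma^2\,d\theta^2$. Let $K_\Sigma$ be the union of the unit speed trajectories which stay in $\{|x|,|\xi|\leq\frac1{10}\}$.

\begin{lemm}\label{l:horseshoe}
Take $\Lambda$ large, then $\supp\kappa$ close to $2\pi\Z$, and then $\varrho$ small. The set $K_\Sigma$ is locally maximal and hyperbolic. Its trajectories with $\dot\theta>0$ form a suspended horseshoe, coded by all sequences $\omega\in\{1,\dots,2^m\}^\Z$ in such a way that
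\begin{equation}\label{e:coding}
|x/\varrho-\omega_j|\leq\tfrac14\quad\text{when }\theta\in\supp\kappa\text{ is near }2\pi j.
\end{equation}
The expansion in one turn is at least $c\Lambda$, where $c>0$ depends only on $G$.
\end{lemm}

\begin{proof}
1. Use $\theta$ as time and put $X:=x/\varrho$, $\Xi:=\xi/\varrho$. The geodesic equations become
\begin{equation}\label{e:ode}
X'=\frac{f_\Sigma}{\sqrt{1-\xi^2}}\,\Xi,\qquad\Xi'=\sqrt{1-\xi^2}\,\big(\varrho X^2+\Lambda\kappa(\theta)G(X)\big).
\end{equation}
We first bound $X$ and $\Xi$ on $K_\Sigma$ by a constant depending only on $\Lambda$ and $G$.

If $X>X_*$ at some time, then $X$ increases out of the region in at least one time direction. So $X\leq X_*$. Next, $\Xi$ can decrease only while $|X|\leq X_*$, and by at most $\Lambda$ in a period. A large positive value of $\Xi$ would therefore carry $X$ past $X_*$ in the future, and a large negative value would do so in the past. So $\Xi$ is bounded. Finally, while $X<-X_*$, the variable $\Xi$ gains at least $\Lambda/2$ in each period. Such excursions thus have bounded duration, and $X$ is bounded below.

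2. Let $\varrho\to0$, and then let $\supp\kappa$ shrink to $2\pi\Z$. The return map of~\eqref{e:ode} to the section $\{\theta=-\pi\}$ converges, in $C^1$ on compact sets, to a free motion interrupted by one kick. The orbits of the limiting map correspond to the solutions of
\begin{equation}\label{e:kick}
X_{j+1}-2X_j+X_{j-1}=2\pi\Lambda G(X_j).
\end{equation}

Consider a bounded solution. By convexity, $X_j\leq X_*$ for all $j$, and $X_j\geq-X_*$ for some $j$. If $X_j<-X_*$, then~\eqref{e:kick} gives $X_j\leq X_*-\pi\Lambda$. If $|X_j|\leq X_*$, it gives $X_{j\pm1}\geq-3X_*-\pi\Lambda/2$. For large $\Lambda$ it follows that $|X_j|\leq X_*$ for all $j$. Hence $G(X_j)=\cO(\Lambda^{-1})$, so $X_j$ is within $\cO(\Lambda^{-1})$ of a zero $\omega_j$ of $G$.

Conversely, given $\omega$, invert $G$ near each $\omega_j$. This turns~\eqref{e:kick} into a fixed point equation for a contraction in $\ell^\infty$, which has a unique solution near $\omega$. This is the anti-integrable limit of~\cite{AA}. The linearized recurrence has middle coefficient $2+2\pi\Lambda G'(X_j)$, whose absolute value is at least a fixed multiple of $\Lambda$. The cone criterion gives hyperbolicity with the stated expansion.

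3. By Step~1 and compactness, the intersection of $K_\Sigma\cap\{\dot\theta>0\}$ with the section lies in an arbitrarily small neighborhood of this limiting horseshoe. By structural stability it equals the continuation of the horseshoe. Finally~\eqref{e:coding} holds because $\Xi$ is bounded independently of $\kappa$.
\end{proof}

A horseshoe of a smooth surface diffeomorphism is bi-Lipschitz to the product of its stable and unstable Cantor sets, and these are Ahlfors regular. When the map preserves area they have the same dimension; see~\cite{PT}. Call it $\nu$. Then $K_\Sigma$ has box dimension $1+2\nu$, and
\begin{equation}\label{e:nu}
0<\nu\leq\frac{m\log2}{\log(c\Lambda)}.
\end{equation}

\subsection{Coupling to the slow variables}

Enumerate $\{0,1\}^m$ as $e_1,\dots,e_{2^m}$. Fix $\alpha\in C_c^\infty(\R;\R^m)$ with $\alpha=e_k$ on $[k-\frac14,k+\frac14]$. Our final metric $g$ is~\eqref{e:ansatz} with
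$$
f:=f_1+\chi(x)\psi(y/s)F(x,\theta),\qquad v:=v_1+\varrho^2\psi(y/s)\kappa(\theta)\alpha(x/\varrho).
$$

\begin{proof}[Proof of Proposition~\ref{p:example}]
1. As $\varrho\to0$ with the other parameters fixed, $g\to g_1$ in $C^1$. The Hamiltonian vector fields thus converge uniformly on compact sets. Trapped geodesics stay in $B(0,2)$, so by the Arzel\`a--Ascoli theorem their limits are trapped geodesics of $g_1$. By Lemma~\ref{l:circle}, for small $\varrho$ the set $K$ lies in an arbitrarily small phase space neighborhood of the two oriented circles. In that neighborhood
$$
f=f_\Sigma(x,\theta),\qquad v=\mathsf Ly+\varrho^2\kappa(\theta)\alpha(x/\varrho).
$$
So~\eqref{e:fibers} holds with $\ell_i=l_if^{-2}\sigma$, which does not vanish. In particular $\eta=0$ on $K$, and $w(K)\subset K_\Sigma$.

2. On $\{\eta=0\}$, over the geodesic with code $\omega$, the fiber variable solves
\begin{equation}\label{e:lift}
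\frac{dy}{d\theta}=\mathsf Ly+\varrho^2\kappa(\theta)e_{\omega_j}\quad\text{for }|\theta-2\pi j|\leq\pi,
\end{equation}
by~\eqref{e:coding}. This equation has exactly one bounded solution, and that solution is $\cO(\varrho^2)$. So $w\colon K\to K_\Sigma$ is a homeomorphism conjugating the flows. Together with~\eqref{e:nu}, this proves~(3) with $\nu$ as small as we wish.

Along $K\cap\{\dot\theta>0\}$, the linearized return map is block triangular in the variables $\eta$, $(x,\xi)$, $y$. Its diagonal blocks are $e^{-2\pi\mathsf L}$, the linearized return map of the horseshoe, and $e^{2\pi\mathsf L}$. Each of them is uniformly hyperbolic, hence so is the whole cocycle. Time reversal handles the other component. This proves~(1).

3. Now take every $l_i$ positive, so that $e^{2\pi\mathsf L}=2I$. On the section $\{\theta=-\pi\}$, the bounded solution of~\eqref{e:lift} is
$$
y(\omega)=-c_1\sum_{j\geq0}2^{-j}e_{\omega_j},\qquad c_1>0.
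$$
It depends only on the future $\omega^+=(\omega_j)_{j\geq0}$. The map $y$ sends the uniform Bernoulli measure on futures to normalized Lebesgue measure on a cube in $\R^m$.

The section of $K\cap\{\dot\theta>0\}$ is therefore bi-Lipschitz to a product of two spaces. One is the stable Cantor set of the horseshoe, which is Ahlfors regular of dimension $\nu$. The other is the space of futures with the metric
$$
d_u(\omega^+,\tilde\omega^+)+|y(\omega^+)-y(\tilde\omega^+)|,
$$
where $d_u$ is the metric of the unstable Cantor set.

In the second space, a ball of radius $2^{-j}$ has Bernoulli measure $\cO(2^{-jm})$, by projecting to $y$. On a cylinder of length $j$ we have $d_u=\cO((c\Lambda)^{-j})=\cO(2^{-j})$; here we use that the base expands faster than the fiber. So the ball contains a cylinder of length $j+\cO(1)$, whose measure is comparable to $2^{-jm}$. Thus the second space is Ahlfors regular of dimension $m$. Adding the flow direction, we conclude that $K$ is Ahlfors regular of dimension $1+m+\nu=n-1+\nu$.
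\end{proof}

\noindent\textbf{Remark.} Steps~1 and~2 allow any signs of the $l_i$. Suppose that $n\geq4$, and that $m_+\geq1$ of the $l_i$ are positive and $m_-\geq1$ are negative. Solving~\eqref{e:lift} shows that, for $\dot\theta>0$, the unstable and stable slices of $K$ project onto cubes of dimensions $m_+$ and $m_-$. The exponent of Theorem~\ref{t:min} is then at least $\min(m_+,m_-)$, whereas Theorem~\ref{t:fibers} still gives the exponent $\nu$.

\end{document}
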